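# The Compressible Euler Limit of the Boltzmann Equation with Weak Conservative Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the compressible Euler equations from global renormalised solutions of the Boltzmann equation, for hard spheres and cut-off hard potentials, perturbed by a conservative noise of Landau type. The intensity of the noise may be an arbitrarily high power of the Knudsen number. The limit holds as long as the Euler solution is $C^1$, whatever its amplitude. The initial data need to be close to the local Maxwellian in relative entropy only. Neither local energy conservation nor any moment beyond the energy is assumed.

The proof weights the relative entropy by the temperature, which replaces the cubic energy flux by the entropy flux. The entropy dissipation of the noise, combined with compensated integrability, gives a weighted $L^{17/15}$ bound that controls this flux. For the unperturbed equation we obtain the limit conditionally: a polynomial bound on any $L^p$ norm with $p>1$ suffices.

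*2020 Mathematics Subject Classification:* 35Q20, 35Q31, 76P05, 82C40.

**Contents.** 1. Introduction. 2. Preliminary. 3. Entropy dissipation and higher integrability estimates. 4. Existence of entropy solutions. 5. Closure estimates for the fluxes. 6. Passage to the hydrodynamic limit.

## 1. Introduction

A dilute gas can be described by a kinetic equation for the distribution of its particles, or by fluid equations for its density, velocity and temperature. The second description should follow from the first when the mean free path is small. For incompressible fluids, this passage has been justified for global weak solutions of the Boltzmann equation, under the physical bounds on mass, energy and entropy alone. For the compressible Euler equations, the known derivations use perturbative solutions, which are bounded and decay rapidly in velocity. Extending them to weak solutions is a long-standing problem; see [SR09, Chapter 6].

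We solve this problem for the Boltzmann equation with a vanishing conservative noise, in the spirit in which Olla, Varadhan and Yau [OVY93] treated Hamiltonian dynamics.

On the unit torus $\mathbb T^3$, the Boltzmann equation with Knudsen number $\varepsilon$ reads
$$
\partial_tf+v\cdot\nabla_xf=\frac1\varepsilon Q(f,f),\qquad Q(f,f)=\int_{\mathbb R^3\times\mathbb S^2}B\,(f'f'_*-ff_*)\,d\sigma\,dv_* .\tag{1.1}
$$
Here $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. The entropy dissipation at a point $x$ is
$$
D(f)=\frac14\int B\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma\,dv_*\,dv\ \ge0 .
$$
As $\varepsilon\to0$, one expects $f$ to approach the local Maxwellian $M=\varrho\,(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$, where
$$
\partial_t\varrho+\operatorname{div}(\varrho u)=0,\qquad \varrho\,(\partial_tu+u\cdot\nabla u)+\nabla(\varrho\theta)=0,\qquad \partial_t\theta+u\cdot\nabla\theta+\tfrac23\theta\operatorname{div}u=0 .\tag{1.2}
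$$
We measure the distance to $M$ by the relative entropy
$$
h=f\log\frac fM-f+M,\qquad H(f|M)=\int_{\mathbb R^3}h\,dv,\qquad \mathcal H(f|M)=\int_{\mathbb T^3}H(f|M)\,dx .
$$

### 1.1. From a Kac-like particle system to the noise operator

We take the noise from the work of Duong, He and Wu [DHW26] on the fluctuating Landau equation. It acts on pairs of particles, is antisymmetric in the pair, and is orthogonal to the relative velocity. Set
$$
a(z)=\frac{|z|^2\,\mathrm{Id}-z\otimes z}{1+|z|^2},\qquad b=\operatorname{div}a,
$$
and let $Z_{ij}=-Z_{ji}$, $i<j$, be independent Brownian motions in $\mathbb R^3$. The particles receive the kicks
$$
dV_i=\frac{2\nu}N\sum_jb(V_i-V_j)\,dt+\sqrt{\frac{2\nu}N}\sum_ja(V_i-V_j)^{1/2}\,dZ_{ij},
$$
regardless of their positions. These kicks conserve the total momentum and energy. Their formal mean-field limit is $\nu\mathcal N(f)$, where
$$
\mathcal N(f)=\nabla_v\cdot\int_{\mathbb T^3\times\mathbb R^3}a(v-v_*)\big(f_*\nabla_vf-f\nabla_{v_*}f_*\big)\,dx_*\,dv_*,\qquad f_*=f(t,x_*,v_*).
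$$
This operator preserves the global conservation laws, the H-theorem and the global Maxwellians. We study the equation
$$
\partial_tf+v\cdot\nabla_xf=\frac1\varepsilon Q(f,f)+\nu\,\mathcal N(f).\tag{1.3}
$$
The particle system is only a motivation and plays no part in the proofs.

In [DHW26], the dissipation of the pair noise is converted into a weighted Fisher information, with a constant depending on the entropy, in order to obtain compactness. We use the same mechanism to prevent any part of the gas from becoming extremely cold.

### 1.2. Large velocities and the role of the noise

The time derivative of $\mathcal H(f|M)$ contains the term $\iint\nabla_x\theta^{-1}\cdot v\,|v|^2f$. The physical bounds control only two velocity moments, so this term need not even be finite.

We work instead with $\int\theta H(f|M)\,dx$. The coefficient of $|v|^2$ in $\theta\log M$ is constant, so only the total energy is needed. The price is the entropy flux $\int vf\log f\,dv$. We show that values $f\le\Lambda$ cost only a factor $\exp(C\sqrt{\log\Lambda})$ in Grönwall's lemma, which is smaller than every positive power of $\Lambda$. A polynomial bound on the size of $f$ is therefore enough.

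The function $f$ can be large because the gas is dense or because it is cold. The conservation of mass and momentum limits high densities at moderate temperature, by a theorem of Serre. The collision operator does not limit low temperatures, since a cold Maxwellian is an equilibrium. The noise does: it couples a cold parcel to the rest of the gas, and its dissipation is very large on such a parcel.

### 1.3. Main results

Entropy solutions are introduced in Definition 2.3. They are renormalised solutions that satisfy the standard balance laws and the local entropy inequality.

**Theorem 1.1.** *Let Assumptions 2.1 and 2.2 hold. Let $\varepsilon,\nu\in(0,1]$, and let $f_0$ be a probability density with $\mathcal H_0:=\mathcal H(f_0|M_0)\le1$. Then (1.3) has at least one entropy solution on $[0,T]$ with datum $f_0$. Every such solution satisfies*
$$
\operatorname*{ess\,sup}_{t\in[0,T]}\mathcal H(f_t|M_t)+\frac1\varepsilon\int_0^T\!\!\int_{\mathbb T^3}D(f)\,dx\,dt\ \le\ C\,e^{C\sqrt{|\log\nu|}}\,\big(\mathcal H_0+\varepsilon+\nu\big).\tag{1.4}
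$$
*The constant $C$ depends only on $B$, $T$ and the Euler solution.*

The right-hand side tends to zero whenever
$$
\mathcal H_0+\varepsilon+\nu\to0\qquad\text{and}\qquad|\log\nu|=o\big(\log^2(\mathcal H_0+\varepsilon)\big).
$$
The density, momentum and energy then converge to those of the Euler solution in $L^\infty(0,T;L^1(\mathbb T^3))$; see Remark 5.3.

For example, if $\mathcal H_0\le\varepsilon$ and $\nu=\varepsilon^k$ with any $k\ge1$, the bound is $\varepsilon^{1-o(1)}$. Every family of data with $\mathcal H_0\to0$ is covered by taking $\nu=\min(1,\mathcal H_0+\varepsilon)$. The data may be unbounded, may vanish on open sets, and may have no finite moment of order greater than two.

The second result concerns the equation without noise.

**Theorem 1.2 (A criterion for the unperturbed equation).** *Let Assumptions 2.1 and 2.2 hold, and let $p>1$ and $\varepsilon\in(0,1]$. Let $f_0$ be as in Theorem 1.1. Let $f$ be an entropy solution of (1.1) with datum $f_0$, and suppose that $L:=2+\|f\|_{L^p((0,T)\times\mathbb T^3\times\mathbb R^3)}$ is finite. Then*
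$$
\operatorname*{ess\,sup}_{t\in[0,T]}\mathcal H(f_t|M_t)\le C\,e^{C\sqrt{\log(L/\varepsilon)}}\,(\mathcal H_0+\varepsilon),
$$
*where $C$ depends only on $p$, $B$, $T$ and the Euler solution.*

Thus, for $\mathcal H_0\le\varepsilon$, the Euler limit can fail only if every $L^p$ norm with $p>1$ exceeds $\exp(c\log^2\varepsilon)$ along a subsequence.

Theorem 1.2 is conditional. We do not know that the DiPerna–Lions solutions of (1.1) satisfy an $L^p$ bound or the local entropy inequality, and the unconditional problem at $\nu=0$ remains open. Neither theorem applies after the formation of shocks.

### 1.4. Strategy of the proof

The argument has four steps.

- **Step 1.** We combine the Fisher information supplied by the noise with compensated integrability. This bounds $\langle v\rangle^{-2}f$ in $L^{17/15}$, uniformly in $\varepsilon$ (Section 3).
- **Step 2.** The same bound makes the entropy flux compact, and we construct solutions satisfying the local entropy inequality (Section 4).
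- **Step 3.** At each point $x$, we bound the stress and the relative entropy flux by $H$, $\sqrt D$ and a remainder supported where $f>\Lambda$ (Section 5).
- **Step 4.** We derive the temperature-weighted entropy inequality and choose $\Lambda$ to be a power of $1/\nu$ (Section 6).

### 1.5. Comments on the literature

**The compressible Euler limit.** Nishida [Nis78] and Ukai and Asano [UA83] treated analytic data for short times. Caflisch [Caf80] used the Hilbert expansion, which was later combined with $L^2$–$L^\infty$ estimates [GJJ10]. These works construct particular solutions in weighted spaces of bounded functions. The derivation of fluid equations from hard spheres in [DHM25] also passes through regular solutions of (1.1). A recent review is [PS26].

**Weak solutions and relative entropy.** Renormalised solutions were constructed in [DL89], and with an additional velocity diffusion in [DL88]. The programme of [BGL93] led to the incompressible Navier–Stokes and Euler limits [LM01, SR03, GSR09]; see [BK26] for a recent quantitative approach to the latter.

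Yau's relative entropy method [Yau91] gives compressible limits for kinetic models without an energy equation [BV05, CK26]. When there is one, the cubic flux has been avoided by making velocities bounded [OVY93] or by assuming Gaussian tails [NY03]. To our knowledge, Theorem 1.1 is the first compressible Euler limit for large-data weak solutions of an equation with the classical Boltzmann collision operator, with or without added noise.

**Ideas taken from earlier work.** The temperature weight comes from continuum thermomechanics [Daf79]. It was developed for weak–strong uniqueness by Feireisl and Novotný [FN12], and by Březina and Feireisl [BF18], who control the entropy flux through a minimum entropy principle. No such principle is known for (1.1), and Section 3 provides a substitute.

Compensated integrability, including its application to the mass–momentum tensor of a gas, is due to Serre [Ser18, Ser19]. The momentum defect measure is from [LM01], and the square-root relaxation estimate follows [GSR09]. The entropy-dependent ellipticity of Landau operators goes back to [DV00, Des15]. Conservative Landau particle systems are studied in [FG17], and spatially delocalised Landau operators in [DH25].

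### 1.6. Structure of the paper

Section 2 contains the assumptions, the notion of solution and two known inequalities. Sections 3 and 4 give the a priori estimates and the existence proof. Section 5 estimates the fluxes, and Section 6 completes the proofs of both theorems.

## 2. Preliminary

We write $\langle v\rangle=(1+|v|^2)^{1/2}$, $\rho=\int f\,dv$ and $\mathcal T=\partial_t+v\cdot\nabla_x$. The symbols $\int_v$, $\int_x$ and $\int_{x,v}$ denote integrals over $\mathbb R^3$, $\mathbb T^3$ and their product. The gain and loss parts of $Q$ are $Q^+$ and $Q^-$. We write $X\lesssim Y$ for $X\le CY$, where $C$ never depends on $\varepsilon$, $\nu$ or $\Lambda$.

For $\Lambda\ge3$, we set
$$
\tilde f=\langle v\rangle^{-2}f,\qquad r_\Lambda(f)=\int_v\langle v\rangle f\log_+\frac{\tilde f}\Lambda,\qquad \mathcal R_\Lambda(f)=\int_0^T\!\!\int_xr_\Lambda(f).
$$

### 2.1. Assumptions

**Assumption 2.1 (Collision kernel).** The kernel is $B=|v-v_*|^\gamma B_0(\cos\vartheta)$, where $\vartheta$ is the deflection angle, $0\le\gamma\le1$, and $0<\inf B_0\le\sup B_0<\infty$. This includes hard spheres.

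**Assumption 2.2 (Euler solution).** The triple $(\varrho,u,\theta)\in C^1([0,T]\times\mathbb T^3)$ solves (1.2), and $\varrho,\theta>0$.

### 2.2. Auxiliary coefficients

Let $c=\operatorname{div}b$. Then
$$
b(z)=-\frac{2z}{1+|z|^2},\qquad |b|\le1,\qquad|c|\le6 .
$$
Put $F=\int_xf$ and $(\bar a,\bar b,\bar c)=(a,b,c)*_vF$. These coefficients do not depend on $x$, are smooth in $v$, and satisfy $\mathcal N(f)=\nabla_v\cdot(\bar a\nabla_vf-\bar bf)$. For smooth $f$, integration by parts gives
$$
\int_vv\,\mathcal N(f)=2\int_v\bar bf,\qquad \int_v\mathcal N(f)\log f=-I(f)-\int_v\bar cf,\qquad I(f):=4\int_v\bar a\nabla_v\sqrt f\cdot\nabla_v\sqrt f .
$$
Moreover,
$$
\int_{x,v}|v|^2\mathcal N(f)=\iint k(v,v_*)FF_*\,dv\,dv_*,\qquad k(v,v_*)=-4\,\frac{|v|^2-|v_*|^2}{1+|v-v_*|^2}.\tag{2.1}
$$
The kernel $k$ is antisymmetric, so this integral vanishes. Also, $|k|\le2|v+v_*|$.

### 2.3. Definition of solutions

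We write $[\,\cdot\,]_0^t$ for the value at time $t$ minus the value computed from $f_0$.

**Definition 2.3 (Entropy solution).** Let $\nu\in[0,1]$, and let $f\ge0$ satisfy
$$
f(1+|v|^2+|\log f|)\in L^\infty_tL^1_{x,v},\qquad\langle v\rangle f\log f\in L^1_{t,x,v},\qquad\nu\nabla_v\sqrt f\in L^2_{\rm loc}.
$$
We call $f$ an entropy solution with datum $f_0$ if the following two conditions hold.

(i) Let $\beta\in C^2([0,\infty))$, with $\beta(0)=0$ and $\beta'$ compactly supported. Then $\beta'(f)Q^\pm(f,f)\in L^1_{\rm loc}$, and
$$
\mathcal T\beta(f)=\frac1\varepsilon\beta'(f)Q(f,f)+\nu\Big[\nabla_v\cdot\big(\bar a\nabla_v\beta(f)-\bar b\beta(f)\big)-\beta''(f)\,\bar a\nabla_vf\cdot\nabla_vf-\bar c\,\big(f\beta'(f)-\beta(f)\big)\Big]\tag{2.2}
$$
in distributions, with initial datum $\beta(f_0)$.

(ii) There is a weakly measurable family $\mathsf m_t$ of measures on $\mathbb T^3$, with values in the positive semidefinite symmetric matrices, with the following property. For almost every $t$, and all $C^1$ functions $\phi,\mathbf w,\psi$ of $(t,x)$ with $\psi\ge0$,
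$$
\Big[\int_{x,v}\phi f\Big]_0^t=\int_0^t\!\!\int_{x,v}f\,\mathcal T\phi,\tag{2.3}
$$
$$
\Big[\int_{x,v}\mathbf w\cdot vf\Big]_0^t=\int_0^t\Big(\int_{x,v}f\,\mathcal T(\mathbf w\cdot v)+\int_x\nabla\mathbf w:d\mathsf m_s+2\nu\int_{x,v}\mathbf w\cdot\bar bf\Big)ds,\tag{2.4}
$$
$$
\int_{x,v}|v|^2f_t+\operatorname{tr}\mathsf m_t(\mathbb T^3)\le\int_{x,v}|v|^2f_0,\tag{2.5}
$$
$$
\Big[\int_{x,v}\psi f\log f\Big]_0^t+\int_0^t\!\!\int_x\psi\Big(\frac{D(f)}\varepsilon+\nu I(f)\Big)\le\int_0^t\!\!\int_{x,v}\big(f\log f\ \mathcal T\psi-\nu\psi\,\bar cf\big).\tag{2.6}
$$

Positive classical solutions with rapid decay are entropy solutions with $\mathsf m=0$. Our estimates use only condition (ii).

### 2.4. Two known inequalities

**Lemma 2.4 (Serre [Ser18, Ser19]).** *Every smooth, compactly supported field $\mathbb A$ of positive semidefinite symmetric $4\times4$ matrices on $\mathbb R^4$ satisfies*
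$$
\int_{\mathbb R^4}(\det\mathbb A)^{1/3}\le C\,\|\operatorname{Div}\mathbb A\|_{L^1}^{4/3},
$$
*where the divergence is taken row by row.*

**Lemma 2.5 (Spectral gap [BM05]).** *Let $M$ be a Maxwellian, and let $\Pi$ be the orthogonal projection in $L^2(M\,dv)$ onto $\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$. Then*
$$
\int_vM(g-\Pi g)^2\le C\int\min(1,|v-v_*|)\,MM_*\,(g'+g_*'-g-g_*)^2\,d\sigma\,dv_*\,dv .
$$

By translation and scaling, the constant in Lemma 2.5 is uniform when $(\varrho,u,\theta)$ ranges over a compact subset of $(0,\infty)\times\mathbb R^3\times(0,\infty)$.

## 3. Entropy dissipation and higher integrability estimates

This section contains the a priori estimate for which the noise is needed.

**Proposition 3.1.** *Let $\nu\in(0,1]$. Let $f$ be an entropy solution whose datum has mass in $[\frac12,1]$ and satisfies $\int_{x,v}f_0(|v|^2+|\log f_0|)\le K$. Then, for all $\Lambda\ge3$,*
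$$
\int_0^T\!\!\int_{x,v}\tilde f^{\,17/15}\le C\nu^{-3/5},\qquad \mathcal R_\Lambda(f)\le C\Lambda^{-1/30}\nu^{-3/20},\tag{3.1}
$$
*where $C$ depends only on $K$ and $T$.*

We first record the ellipticity of the noise.

**Lemma 3.2.** *Let $F\ge0$ have mass at least $\frac12$, and let $\int_vF(|v|^2+\log_+F)\le K'$. Then $a*F\ge c_0\langle v\rangle^{-2}\,\mathrm{Id}$, where $c_0=c_0(K')>0$.*

*Proof.* Fix $v$ and a unit vector $e$. We have
$$
e\cdot a(v-v_*)e=\frac{d(v_*)^2}{1+|v-v_*|^2},
$$
where $d(v_*)$ is the distance from $v_*$ to the line $v+\mathbb Re$.

Choose $R$ and $S$, depending only on $K'$, so that each of the sets $\{|v_*|>R\}$ and $\{F>S\}$ has $F$-mass at most $\frac18$. The tube $\{d<\eta,\ |v_*|\le R\}$ has volume at most $2\pi R\eta^2$. Choose $\eta$ so that $2\pi R\eta^2S=\frac18$.

The set $\{d\ge\eta,\ |v_*|\le R\}$ then has $F$-mass at least $\frac18$. On this set, $1+|v-v_*|^2\le2(1+R^2)\langle v\rangle^2$, which proves the claim. ∎

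*Proof of Proposition 3.1.*

**Step 1: The Fisher information.** By (2.3) and (2.5), the mass is constant and the energy is bounded. The inequality $f\log_-f\le|v|^2f+e^{-|v|^2}$ bounds the negative part of the entropy. Taking $\psi=1$ in (2.6) therefore gives
$$
\operatorname*{ess\,sup}_t\int_{x,v}f(1+|v|^2+|\log f|)+\int_0^T\!\!\int_x\Big(\frac{D(f)}\varepsilon+\nu I(f)\Big)\le C.\tag{3.2}
$$
Jensen's inequality gives $\int_vF\log_+F\le\int_{x,v}f\log_+f$, so Lemma 3.2 applies at almost every time. Set
$$
\tilde\rho=\int_v\tilde f,\qquad J=4\int_v\big|\nabla_v\sqrt{\tilde f}\,\big|^2 .
$$
Then $J\lesssim I(f)+\rho$, and hence
$$
\int_0^T\!\!\int_xJ\le\frac C\nu.\tag{3.3}
$$

**Step 2: Compensated integrability.** Define $\mathbb A[f]=\int_v(1,v)\otimes(1,v)f$. Take $\chi\in C_c^\infty(\mathbb R^3;[0,1])$ equal to one on a period cell. Fix a time $t_1$ at which (2.3) and (2.4) hold, and consider the matrix measure on $\mathbb R^4$
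$$
\mathbf 1_{(0,t_1)}(t)\,\chi(x)\left(\mathbb A[f]+\begin{pmatrix}0&0\\0&\mathsf m_t\end{pmatrix}\right).
$$
By (2.3) and (2.4), its divergence consists of three parts: the mass and momentum densities at times $0$ and $t_1$, the terms containing $\nabla\chi$, and the source $2\nu\chi\int_v\bar bf$. By (2.5) and the mass bound, its total variation is at most $C$.

We mollify this measure and apply Lemma 2.4. The determinant is monotone on positive semidefinite matrices, so we may discard $\mathsf m$. We then remove the mollification by Fatou's lemma and let $t_1\uparrow T$. The result is
$$
\int_0^T\!\!\int_x\big(\det\mathbb A[f]\big)^{1/3}\le C.\tag{3.4}
$$

**Step 3: A lower bound on the determinant.** Fix $(t,x)$ with $\tilde\rho>0$ and $J<\infty$. Let $\bar v$ and $\mathsf C$ be the mean and covariance of $\tilde f/\tilde\rho$. For every unit vector $e$, integration by parts and the Cauchy–Schwarz inequality give
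$$
\tilde\rho=-\int_v\big(e\cdot(v-\bar v)\big)\,e\cdot\nabla_v\tilde f\le\big(\tilde\rho\ e\cdot\mathsf Ce\big)^{1/2}J^{1/2}.
$$
This is the Cramér–Rao bound $\mathsf C\ge(\tilde\rho/J)\,\mathrm{Id}$. Since $f\ge\tilde f$, it follows that
$$
\det\mathbb A[f]\ge\det\mathbb A[\tilde f]=\tilde\rho^{\,4}\det\mathsf C\ge\tilde\rho^{\,7}J^{-3}.
$$

**Step 4: Interpolation.** The Gagliardo–Nirenberg inequality for $\sqrt{\tilde f}$ in $\mathbb R^3_v$ yields
$$
\int_v\tilde f^{\,17/15}\lesssim\tilde\rho^{\,14/15}J^{1/5}=\big(\tilde\rho^{\,7/3}J^{-1}\big)^{2/5}J^{3/5}\le\Big(\big(\det\mathbb A[f]\big)^{1/3}\Big)^{2/5}J^{3/5}.
$$
Hölder's inequality, (3.3) and (3.4) give the first bound in (3.1).

For the second, we use $\log_+y\le30\,y^{1/30}$ and the identity
$$
\langle v\rangle f\,\tilde f^{\,1/30}=\big(\langle v\rangle^2f\big)^{3/4}\big(\tilde f^{\,17/15}\big)^{1/4}.
$$
Another application of Hölder's inequality finishes the proof. ∎

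## 4. Existence of entropy solutions

We adapt the compactness method of [DL88, DL89]. The additional conclusion is the local entropy inequality (2.6), which Proposition 3.1 allows us to keep in the limit. In this section $\varepsilon$ and $\nu$ are fixed, and constants may depend on them.

**Proposition 4.1.** *Let $\varepsilon,\nu\in(0,1]$, and let Assumption 2.1 hold. For every probability density $f_0$ with $\int_{x,v}f_0(|v|^2+|\log f_0|)<\infty$, equation (1.3) has an entropy solution.*

### 4.1. A chain rule

**Lemma 4.2.** *Let $w$ be bounded, with $\nabla_vw\in L^2_{\rm loc}$. Suppose that*
$$
\mathcal Tw=\nabla_v\cdot G+S+\mu
$$
*with datum $w_0$, where $G\in L^2_{\rm loc}$, $S\in L^1_{\rm loc}$ and $\mu$ is a finite measure. Then, for $\Gamma\in C^2$,*
$$
\mathcal T\Gamma(w)=\nabla_v\cdot\big(\Gamma'(w)G\big)-\Gamma''(w)\,G\cdot\nabla_vw+\Gamma'(w)S+\mu'
$$
*with datum $\Gamma(w_0)$, where $\|\mu'\|\le\|\Gamma'\|_\infty\|\mu\|$.*

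*Proof.* Convolve in $x$ at scale $\eta$ and in $v$ at scale $\eta^2$. The commutator with $v\cdot\nabla_x$ is $O(\eta\|w\|_\infty)$. The convolved function is smooth in $(x,v)$ and has bounded variation in $t$, so the ordinary chain rule applies. The contribution of $\mu$ has mass at most $\|\Gamma'\|_\infty\|\mu\|$. All other terms converge in $L^1_{\rm loc}$ as $\eta\to0$. ∎

### 4.2. Proof of Proposition 4.1

**Step 1: The approximate equation.** Let $f_{0,n}=\min(f_0,n)\mathbf 1_{\{|v|\le n\}}$, with $n$ so large that its mass is at least $\frac12$. Let $Q_n$ and $D_n$ be defined with the kernel $\min(B,n)/(1+\rho/n)$.

We set $f_n(t)=f_{0,n}$ for $t\le0$ and delay the coefficients of the noise:
$$
F_n(t)=\int_xf_n(t-\tfrac1n),\qquad\bar a_n=a*F_n+\tfrac1n\mathrm{Id},\qquad\bar b_n=b*F_n,\qquad \bar c_n=c*F_n .
$$
We solve
$$
\mathcal Tf_n=\frac1\varepsilon Q_n(f_n)+\nu\,\nabla_v\cdot(\bar a_n\nabla_vf_n-\bar b_nf_n).
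$$

On each time interval of length $1/n$, the coefficients are known, bounded and smooth in $v$. The linear part is a forward Kolmogorov equation. Its propagator is positive, preserves mass, and is bounded on $L^\infty$ and on each $L^1(\langle v\rangle^j)$.

The operator $Q_n$ is globally Lipschitz on nonnegative functions in $L^1$, and $Q_n^-(f)\le C_nf$. The gain term satisfies $\|Q_n^+(f)\|\le C_{n,j}\|f\|$ in $L^1(\langle v\rangle^j)$ and in $L^\infty$. For the latter, reduce to $\vartheta\le\pi/2$ by symmetry, bound $f'$ by $\|f\|_\infty$, and use the regular change of variables $v_*\mapsto v_*'$.

Picard iteration in Duhamel's formula thus gives a global, nonnegative, bounded solution with all moments finite. The $L^2$ estimate gives $\nabla_vf_n\in L^2$.

**Step 2: Uniform estimates.** The function $f_n$ satisfies (2.3) and (2.4) with $\mathsf m=0$ and $\bar b_n$ in place of $\bar b$.

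Apply Lemma 4.2 with $\Gamma(r)=(r+\delta)\log(r+\delta)-\delta\log\delta$, integrate in $v$, and let $\delta\downarrow0$. The Fisher information term and the gain term converge monotonically, and the others converge by domination. This gives (2.6) for $f_n$, with $D_n$, $\bar a_n$ and $\bar c_n$.

As in (2.1),
$$
\Big[\int_{x,v}|v|^2f_n\Big]_0^t=\nu\int_0^t\!\!\iint k(v,v_*)\Big(\int_xf_n(s,x,v)\Big)F_n(s,v_*)\,dv\,dv_*\,ds+O(1/n).\tag{4.1}
$$
Since $k$ grows linearly, the energy is bounded uniformly in $n$.

The proof of Proposition 3.1 uses only these facts, with Lemma 3.2 now applied to $F_n$. Hence (3.1) and (3.2) hold for $f_n$, uniformly in $n$. In particular, $\nabla_v\sqrt{f_n}$ is bounded in $L^2_{\rm loc}$.

**Step 3: Compactness.** Let $\zeta$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $\ell\ge2$, define
$$
\beta_\ell(0)=0,\qquad\beta_\ell'(r)=\zeta\Big(\frac{\log r}{\log\ell}\Big).
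$$
Then $|\beta_\ell''(r)|\le C/(r\log\ell)$. By (3.2),
$$
\big\|\beta_\ell''(f_n)\,\bar a_n\nabla_vf_n\cdot\nabla_vf_n\big\|_{L^1}\le\frac C{\log\ell}.\tag{4.2}
$$

The functions $\int_v\langle v\rangle f_n$ are equi-integrable in $(t,x)$ by (3.2). Therefore $\beta_\ell'(f_n)Q_n^-$ is locally equi-integrable. So is $\beta_\ell'(f_n)Q_n^+$, because for every $S>1$,
$$
Q_n^+\le S\,Q_n^-+\frac{d_n}{\log S},\qquad\text{where }d_n\ge0\text{ and }\int_vd_n=4D_n .
$$

By Lemma 4.2, $\mathcal T\beta_\ell(f_n)$ is bounded in $L^1_{\rm loc}+\nabla_v\cdot L^2_{\rm loc}$. A bounded sequence with this property has velocity averages that are relatively compact in $L^1_{\rm loc}$ [DLM91]. Since $\nabla_v\beta_\ell(f_n)$ is bounded in $L^2_{\rm loc}$, the sequence $\beta_\ell(f_n)$ is itself relatively compact, as in [Lio94].

By (3.2), after passing to a subsequence, $f_n\to f$ almost everywhere and in $L^1(\langle v\rangle^{3/2})$. Consequently $F_n\to F$ in $L^1_{t,v}(\langle v\rangle)$. The coefficients $\bar a_n,\bar b_n,\bar c_n$ converge boundedly to $\bar a,\bar b,\bar c$, uniformly in $v$, for almost every $t$.

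**Step 4: The renormalised equation.** Since $B\lesssim\langle v\rangle\langle v_*\rangle$, a further subsequence satisfies $Q_n^\pm(f_n)\to Q^\pm(f,f)$ in $L^1_v$ for almost every $(t,x)$. By Vitali's theorem, $\beta_\ell'(f_n)Q_n^\pm$ converges in $L^1_{\rm loc}$.

Hence $w=\beta_\ell(f)$ satisfies (2.2), except that the term containing $\beta_\ell''$ is replaced by a measure. By (4.2), this measure has mass at most $C/\log\ell$.

Now let $\beta$ be as in Definition 2.3, and take $\ell$ so large that $\operatorname{supp}\beta'\subset[0,\ell)$. Then $\beta(w)=\beta(f)$, and $w=f$ wherever $\beta'(w)$ or $\beta''(w)$ is nonzero. Lemma 4.2 with $\Gamma=\beta$ gives (2.2) up to a measure of mass $O(1/\log\ell)$. Letting $\ell\to\infty$ proves (2.2).

**Step 5: The balance laws.** Define $\mathsf m$ by the weak-$*$ limit
$$
\int_vv\otimes v\,f_n\ \rightharpoonup\ \int_vv\otimes v\,f+\mathsf m\qquad\text{in }L^\infty(0,T;\mathcal M(\mathbb T^3)).
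$$
It is positive semidefinite by Fatou's lemma, and (2.3) and (2.4) follow. The integral in (4.1) tends to zero by the antisymmetry of $k$, which gives (2.5).

For every $\Lambda\ge3$, we have the pointwise bound
$$
\langle v\rangle f_n|\log f_n|\le\langle v\rangle f_n\log_+\frac{\tilde f_n}\Lambda+C_\Lambda\langle v\rangle^{3/2}f_n+C\langle v\rangle e^{-\langle v\rangle^{1/2}}.
$$
By (3.1), the first term on the right is small in $L^1$ for large $\Lambda$, uniformly in $n$. The second converges in $L^1$. Thus
$$
\langle v\rangle f_n\log f_n\to\langle v\rangle f\log f\quad\text{in }L^1 .
$$
The term containing $D$ is lower semicontinuous by Fatou's lemma. The term containing $I$ is lower semicontinuous by weak convergence of $\nabla_v\sqrt{f_n}$. Therefore (2.6) passes to the limit for almost every $t$. ∎

## 5. Closure estimates for the fluxes

In this section $f\ge0$ is a function of $v$ alone. The Maxwellian $M$ has parameters in a fixed compact subset of $(0,\infty)\times\mathbb R^3\times(0,\infty)$. We set
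$$
\xi=v-u,\qquad\lambda=\log\varrho-\tfrac32\log(2\pi\theta),\qquad\text{so that}\qquad\log M=\lambda-\frac{|\xi|^2}{2\theta}.
$$
We abbreviate $H=H(f|M)$ and $D=D(f)$. The two fluxes to be estimated are the integrals of
$$
\Psi_1(f)=\big(\xi\otimes\xi-\tfrac13|\xi|^2\mathrm{Id}\big)f,\qquad\Psi_2(f)=\xi f\big(\log f-\lambda+\tfrac32\big).
$$

**Proposition 5.1.** *Let $H<\infty$. For every $\Lambda\ge3$,*
$$
\Big|\int_v\Psi_1(f)\Big|+\Big|\int_v\Psi_2(f)\Big|\ \lesssim\ \sqrt{\log\Lambda}\ H+\sqrt D+r_\Lambda(f).\tag{5.1}
$$

### 5.1. The relaxation estimate

Let $G=f/M$ and $g=\sqrt G-1$. Write $g^\perp=g-\Pi g$, and let $\|\cdot\|$ be the norm of $L^2(M\,dv)$. We use the elementary inequalities
$$
Mg^2\le h\le9\,Mg^2\,(1+\log_+G).\tag{5.2}
$$
In particular, $\|g\|^2\le H$.

**Lemma 5.2.** *We have $\|g^\perp\|\lesssim\sqrt D+H$.*

*Proof.* We have $(y-z)\log(y/z)\ge4(\sqrt y-\sqrt z)^2$ and $B\gtrsim\min(1,|v-v_*|)$. Therefore
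$$
\int\min(1,|v-v_*|)\Big(\sqrt{f'f_*'}-\sqrt{ff_*}\Big)^2\lesssim D .
$$
Since $M'M_*'=MM_*$,
$$
\sqrt{f'f_*'}-\sqrt{ff_*}=\sqrt{MM_*}\,\big[(g'+g_*'-g-g_*)+g'g_*'-gg_*\big].
$$
Both $gg_*$ and $g'g_*'$ have norm $\sqrt{4\pi}\,\|g\|^2$ in $L^2(MM_*\,d\sigma\,dv_*\,dv)$. The triangle inequality and Lemma 2.5 give the result. ∎

### 5.2. Proof of Proposition 5.1

**Step 1: The linear part.** Set
$$
P_1=\xi\otimes\xi-\tfrac13|\xi|^2\mathrm{Id},\qquad P_2=\xi\Big(\frac52-\frac{|\xi|^2}{2\theta}\Big).
$$
Both are orthogonal in $L^2(M\,dv)$ to the collision invariants. Define the remainders
$$
E_j=\Psi_j(f)-\Psi_j(M)-2P_jMg,\qquad j=1,2 .
$$
We have $\Psi_2(f)=\xi h-\xi M+P_2f$ and $f-M=M(2g+g^2)$. Hence
$$
E_1=P_1Mg^2,\qquad E_2=\xi h+P_2Mg^2 .\tag{5.3}
$$
Moreover, $\int_v\Psi_j(M)=0$, and Lemma 5.2 gives
$$
\Big|\int_vP_jMg\Big|=\Big|\int_vP_jMg^\perp\Big|\lesssim\sqrt D+H .
$$
It remains to estimate $\int_v|E_j|$.

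**Step 2: The set where $f$ has a heavy tail.** Let
$$
\mathcal U=\{v:\ f(v)>K_0\,e^{-|\xi|}\}.
$$
We fix $K_0\ge1$ so large that $\log G\ge2+|\xi|^2/4\theta$ on $\mathcal U$. On this set, $h\ge\frac12f\log G$ and $\log f\le\log G+C$. Thus
$$
f\big(\langle\xi\rangle^2+\log_+f\big)\lesssim h,\qquad\log_-f\le|\xi|,\qquad M\le fe^{-|\xi|^2/4\theta}\qquad\text{on }\mathcal U.\tag{5.4}
$$

We estimate $E_j$ on $\mathcal U$ from its definition rather than from (5.3). The last inequality in (5.4) gives
$$
|\Psi_j(M)|+|P_j|M|g|\lesssim\langle\xi\rangle^3\sqrt{Mf}\lesssim f\lesssim h .
$$
The first two give
$$
|\Psi_1(f)|\lesssim h,\qquad|\Psi_2(f)|\lesssim h+|\xi|f\log_+f .
$$

To treat the last term, we split the logarithm:
$$
\log_+f\le\min(\log_+f,\log\Lambda)+\log_+\frac f\Lambda\le\sqrt{\log\Lambda}\,\sqrt{\log_+f}+2\log\langle v\rangle+\log_+\frac{\tilde f}\Lambda .
$$
Now $2|\xi|\sqrt{\log_+f}\le|\xi|^2+\log_+f$ and $|\xi|\log\langle v\rangle\lesssim\langle\xi\rangle^2$. By (5.4),
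$$
\int_{\mathcal U}|E_j|\,dv\lesssim\sqrt{\log\Lambda}\ H+r_\Lambda(f).
$$

**Step 3: The complementary set.** Outside $\mathcal U$, we have $\log_+G\lesssim\langle\xi\rangle^2$ and $Mg^2\le\max(f,M)\lesssim e^{-|\xi|}$. By (5.2) and (5.3),
$$
|E_j|\lesssim\langle\xi\rangle^3Mg^2\lesssim\langle\xi\rangle^3e^{-|\xi|}.
$$
If $H\ge\frac12$, the integral of this bound is at most $C\le2CH$. If $H=0$, there is nothing to prove.

Suppose that $0<H<\frac12$, and let $R=2\log(1/H)$. The region $|\xi|>R$ contributes at most $Ce^{-R/2}=CH$.

On $|\xi|\le R$, we decompose $g=\Pi g+g^\perp$. The function $\Pi g$ is a quadratic polynomial whose coefficients are $O(\|g\|)$. Also, $\|g^\perp\|\le\|g\|\le\sqrt H$. Therefore
$$
\int_{|\xi|\le R}\langle\xi\rangle^3Mg^2\lesssim\|g\|^2+\langle R\rangle^3\|g^\perp\|^2\lesssim H+\langle R\rangle^3\sqrt H\,\|g^\perp\| .
$$
The factor $\langle R\rangle^3\sqrt H$ is bounded. By Lemma 5.2, the right-hand side is at most $C(H+\sqrt D)$. Together with Steps 1 and 2, this proves (5.1). ∎

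**Remark 5.3.** The same splitting gives
$$
\int_vf\big(\langle v\rangle^2+|\log f|\big)\lesssim1+H,\qquad\int_v\langle v\rangle^2|f-M|\lesssim\sqrt H+H.\tag{5.5}
$$
On $\mathcal U$, both integrands are bounded by $Ch$, by (5.4). Outside $\mathcal U$, we use $f\le K_0e^{-|\xi|}$ and $|f-M|\lesssim e^{-|\xi|/2}\sqrt M\,|g|$.

## 6. Passage to the hydrodynamic limit

Both theorems follow from one stability estimate, valid with or without noise.

**Proposition 6.1.** *Let Assumptions 2.1 and 2.2 hold, and let $\varepsilon\in(0,1]$ and $\nu\in[0,1]$. Let $f$ be an entropy solution whose datum is a probability density. Then, for every $\Lambda\ge3$,*
$$
\operatorname*{ess\,sup}_{t\in[0,T]}\mathcal H(f_t|M_t)+\frac1\varepsilon\int_0^T\!\!\int_xD(f)\le Ce^{C\sqrt{\log\Lambda}}\big(\mathcal H_0+\varepsilon+\nu+\mathcal R_\Lambda(f)\big).\tag{6.1}
$$

### 6.1. Proof of Proposition 6.1

**Step 1: The weighted entropy.** Define
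$$
\mathcal E(t)=\int_x\theta\,H(f_t|M_t)+\tfrac12\operatorname{tr}\mathsf m_t(\mathbb T^3).
$$
At $t=0$ we use $f_0$ and $\mathsf m_0=0$. Set $\mathsf p=\varrho\theta$ and $\phi=\frac12|u|^2-\theta(\lambda+1)$. Then
$$
\theta H(f|M)=\int_v\Big(\theta f\log f+\tfrac12|v|^2f-u\cdot vf+\phi f\Big)+\mathsf p .
$$

We add (2.6) with $\psi=\theta$, half of (2.5), and (2.3). We then subtract (2.4) with $\mathbf w=u$. The coefficients $\bar b$ and $\bar c$ are bounded, and $I(f)\ge0$. Hence, for almost every $t$,
$$
\mathcal E(t)+\frac1\varepsilon\int_0^t\!\!\int_x\theta D\le\mathcal E(0)+C\nu+\int_0^t\Big(\int_{x,v}W+\int_x\partial_t\mathsf p-\int_x\nabla u:d\mathsf m_s\Big)ds,\tag{6.2}
$$
where
$$
W=f\log f\ \mathcal T\theta+f\,\mathcal T(\phi-u\cdot v)=f(\log f-\lambda-1)\,\mathcal T\theta-f\,\xi\cdot\mathcal Tu-f\theta\,\mathcal T\lambda .
$$

**Step 2: Use of the Euler equations.** Write $\mathcal T=(\partial_t+u\cdot\nabla)+\xi\cdot\nabla$. Since $\nabla\mathsf p/\varrho=\theta\nabla\lambda+\frac52\nabla\theta$, the system (1.2) gives
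$$
\mathcal T\lambda=\xi\cdot\nabla\lambda,\qquad\mathcal T\theta=-\tfrac23\theta\operatorname{div}u+\xi\cdot\nabla\theta,\qquad\mathcal Tu=-\theta\nabla\lambda-\tfrac52\nabla\theta+(\xi\cdot\nabla)u .
$$
The terms in $W$ containing $\nabla\lambda$ cancel. Using
$$
\theta f(\log f-\lambda-1)+\tfrac12|\xi|^2f=\theta(h-M),
$$
we obtain
$$
W=-\tfrac23\operatorname{div}u\ \theta\,(h-M)-\nabla u:\Psi_1(f)+\nabla\theta\cdot\Psi_2(f).
$$

The pressure satisfies $(\partial_t+u\cdot\nabla)\mathsf p=-\frac53\mathsf p\operatorname{div}u$, so $\int_x\partial_t\mathsf p=-\frac23\int_x\mathsf p\operatorname{div}u$. This cancels the contribution of $M$ in $W$. Therefore
$$
\int_{x,v}W+\int_x\partial_t\mathsf p=\int_x\Big(-\tfrac23\operatorname{div}u\ \theta H-\nabla u:\int_v\Psi_1(f)+\nabla\theta\cdot\int_v\Psi_2(f)\Big).
$$

**Step 3: Conclusion.** Since $\mathsf m_s$ is positive semidefinite, $\big|\int_x\nabla u:d\mathsf m_s\big|\lesssim\mathcal E(s)$. We apply Proposition 5.1 at almost every $(s,x)$ and use
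$$
C\sqrt D\le\frac{\theta D}{2\varepsilon}+C'\varepsilon .
$$
Inequality (6.2) becomes
$$
\mathcal E(t)+\frac1{2\varepsilon}\int_0^t\!\!\int_x\theta D\le\mathcal E(0)+C\big(\varepsilon+\nu+\mathcal R_\Lambda(f)\big)+C\sqrt{\log\Lambda}\int_0^t\mathcal E(s)\,ds .
$$
The function $\mathcal E$ is essentially bounded, and $\theta$ is bounded above and below. Grönwall's lemma gives (6.1). ∎

### 6.2. Proof of Theorem 1.1

By (5.5) and $\mathcal H_0\le1$, the datum satisfies the hypothesis of Proposition 3.1, with $K$ depending only on $M_0$. Existence follows from Proposition 4.1.

Let $f$ be any entropy solution, and take $\Lambda=3\nu^{-35}$. Proposition 3.1 gives
$$
\mathcal R_\Lambda(f)\lesssim\nu^{35/30-3/20}=\nu^{61/60}\le\nu .
$$
Since $\sqrt{\log\Lambda}\le2+6\sqrt{|\log\nu|}$, Proposition 6.1 yields (1.4). ∎

### 6.3. Proof of Theorem 1.2

Let $s=(p-1)/2$. We use $\tilde f\le f$, the bound $\log_+y\le y^s/s$, and the Cauchy–Schwarz inequality:
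$$
\mathcal R_\Lambda(f)\le\frac{\Lambda^{-s}}s\Big(\int_0^T\!\!\int_{x,v}\langle v\rangle^2f\Big)^{1/2}\Big(\int_0^T\!\!\int_{x,v}f^p\Big)^{1/2}\lesssim\Lambda^{-s}L^{p/2}.
$$
The energy is bounded by (2.5) and (5.5). Choose $\Lambda=3\,(L^{p/2}/\varepsilon)^{1/s}$. Then $\mathcal R_\Lambda(f)\lesssim\varepsilon$ and $\log\Lambda\lesssim\log(L/\varepsilon)$. The result follows from Proposition 6.1 with $\nu=0$. ∎

**Remark 6.2 (The Fokker–Planck–Boltzmann equation).** Theorem 1.1 also holds when $\mathcal N(f)$ is replaced by $\Delta_vf$, which is the model of [DL88]. In that case one takes $\bar a=\mathrm{Id}$ and $\bar b=\bar c=0$, and adds $6\nu t$ to the right-hand side of (2.5). This term is absorbed by $C\nu$ in (6.2). Lemma 3.2 is not needed, and the rest of the proof is unchanged.
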